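\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\NS}{\mathbb{N}_S}

\begin{document}

\title[Quantum limits for cat maps]{Classification of quantum limits for cat maps in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all semiclassical measures of a quantized ergodic symplectic automorphism of the torus $\T^{2g}$, for any $g$, when the inverse Planck constant runs through the powers of an odd prime. They are exactly the invariant mixtures of Haar measures on periodic torsion translates of coisotropic subtori that satisfy a Bohr--Sommerfeld condition. Along a set of inverse Planck constants of density one, we show that the ergodic components of semiclassical measures are built from measures invariant under coisotropic subtori, and that every ergodic measure of this kind occurs. In both regimes, Kelmer's isotropic subspaces are thus the only source of scars. The proofs combine an uncertainty principle for Weyl operators with bounds for exponential sums along orbits.
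\end{abstract}

\maketitle

\section{Introduction and statement of results}

A basic problem of quantum chaos is to decide which measures on phase space arise as limits of eigenfunctions when the classical dynamics is chaotic. We study it for the quantized linear maps of the torus, or cat maps, introduced by Hannay and Berry \cite{HB}.

Write row vectors in $\Z^{2g}$ as $n=(n_1,n_2)$ with $n_1,n_2\in\Z^g$, and put
\[ \omega(m,n)=m_1\cdot n_2-m_2\cdot n_1,\qquad Q(n)=n_1\cdot n_2. \]
Throughout, $A\in\mathrm{Sp}(2g,\Z)$ preserves $Q$ modulo $2$, which is the usual quantization condition. We assume that $A$ acts ergodically on $\T^{2g}$, that is, none of its eigenvalues is a root of unity. For $N\geqslant1$, the Weyl operators on $\mathcal H_N=L^2((\Z/N\Z)^g)$ are
\begin{equation}
\label{Weyl}
(T_N(n)\psi)(z)=e\left(\frac{Q(n)}{2N}+\frac{n_2\cdot z}{N}\right)\psi(z+n_1).
\end{equation}
There is a unitary operator $U_N$, unique up to a scalar, with $U_N^*T_N(n)U_N=T_N(nA)$; see \cite{Kelmer}. A probability measure $\mu$ on $\T^{2g}$ is \emph{semiclassical along} an infinite set of integers if there are $N\to\infty$ in that set and unit eigenvectors $\psi_N$ of $U_N$ such that
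\begin{equation}
\label{Limit}
\langle T_N(n)\psi_N,\psi_N\rangle\longrightarrow\hat\mu(n):=\int e(n\cdot x)\,\mathrm d\mu(x)\qquad(n\in\Z^{2g}).
\end{equation}
Such measures are $A$-invariant, and they form a weakly closed set. Quantum unique ergodicity is the assertion that Lebesgue measure is the only one.

For $g=1$, Kurlberg and Rudnick \cite{KR} proved quantum unique ergodicity along a set of density one, and Bourgain \cite{BourgainCat} obtained a power rate. Some restriction on $N$ is needed: along a sparse sequence, Faure, Nonnenmacher and De Bi\`evre \cite{FND} constructed limits with half of their mass on a periodic orbit.

In higher dimension, Kelmer \cite{Kelmer} discovered that an invariant rational isotropic subspace produces eigenfunctions concentrated on a proper subtorus, whatever the sequence of $N$. Kurlberg, Ostafe, Rudnick and Shparlinski \cite{KORS} proved quantum unique ergodicity along a set of density one under three assumptions: there is no such subspace, the characteristic polynomial is separable, and no ratio of distinct eigenvalues is a root of unity. Equidistribution along the powers of a fixed prime was obtained by Bhakta and Shparlinski \cite{BS1} under hypotheses on $A$ and on the prime; see also their sequel \cite{BS2}. For unrestricted $N$, there are constraints on the entropy \cite{Riviere} and on the support \cite{DJ} of the limits. To our knowledge, the limits themselves had not been determined in the presence of Kelmer's scars.

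Let $\Lambda\subset\Z^{2g}$ be a primitive sublattice, possibly zero, and let $\xi$ be a character of $\Lambda$ of finite order. The set
\[ Y=Y(\Lambda,\xi)=\{x\in\T^{2g}:e(n\cdot x)=\xi(n)\text{ for all }n\in\Lambda\} \]
is a torsion translate of the subtorus $Y(\Lambda,1)$. We denote its Haar probability measure by $m_Y$. We call $Y$ \emph{coisotropic} if $\omega$ vanishes on $\Lambda$, and \emph{periodic} if $A^kY=Y$ for some $k\geqslant1$. Fix a finite non-empty set $S$ of primes, and let $\NS$ be the set of positive integers with all prime factors in $S$. A coisotropic $Y$ is \emph{$S$-admissible} if the Bohr--Sommerfeld condition
\begin{equation}
\label{BS}
\xi(Nn)=(-1)^{NQ(n)}\qquad(n\in\Lambda)
\end{equation}
holds for some $N\in\NS$. It then also holds for all multiples of $N$.

\begin{theorem}
\label{PrimePower}
Every semiclassical measure along $\NS$ is a countable sum
\begin{equation}
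\label{Mixture}
\mu=\sum_Yc_Ym_Y,\qquad c_Y=c_{AY}\geqslant0,\quad\sum_Yc_Y=1,
\end{equation}
over periodic, coisotropic, $S$-admissible $Y$. Conversely, if $2\notin S$ or $A\equiv I\pmod4$, then every such sum is a semiclassical measure along $\NS$.
\end{theorem}

The first assertion holds more generally for limits \eqref{Limit} of \emph{$\epsilon$-quasimodes}, for any fixed $0<\epsilon\leqslant1$. These are the unit vectors with $\|U_N\psi-\lambda\psi\|\leqslant N^{-\epsilon}$ for some $|\lambda|=1$.

For typical $N$, the answer is less rigid. Call a measure \emph{coisotropic} if it equals $\frac1k\sum_{j=0}^{k-1}A^j_*\nu$ for some $k\geqslant1$, where $\nu$ is a probability measure invariant under $A^k$ and under translations by a periodic coisotropic subtorus.

\begin{theorem}
\label{DensityOne}
There is a set $\mathcal N$ of positive integers of density one with the following properties.
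\begin{enumerate}
\item Almost every ergodic component of a semiclassical measure along $\mathcal N$ is coisotropic.
\item Every ergodic coisotropic measure is semiclassical along $\mathcal N$, and along every subset of $\mathcal N$ of density one.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{QUE}
Quantum unique ergodicity holds along $\NS$, or along $\mathcal N$, if and only if no power of $A$ preserves a non-zero rational isotropic subspace.
\end{corollary}

As an illustration, let $g\geqslant3$ and $A=\operatorname{diag}(C,{}^tC^{-1})$. Suppose that, for each $k\geqslant1$, the characteristic polynomials of $C^k$ and $C^{-k}$ are irreducible and distinct. Along the powers of an odd prime $p$, the ergodic limits are Lebesgue measure, $\nu\times\mathrm{Leb}$ and $\mathrm{Leb}\times\nu$, where $\nu$ is uniform on an orbit of points of $p$-power order. Along $\mathcal N$, any ergodic $\nu$ can appear.

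\medskip

The distinction behind both theorems is between two kinds of frequencies. We call $n\in\Z^{2g}$ \emph{isotropic} if it lies in a rational isotropic subspace preserved by a power of $A$. All other frequencies disappear in the limit.

\begin{theorem}
\label{Decay}
Given $0<\epsilon\leqslant1$, there is a $\delta=\delta(g,\epsilon)>0$ such that
\[ \langle T_N(n)\psi,\psi'\rangle\ll_{\epsilon}N^{-\delta} \]
for all $N\in\NS$, all $\epsilon$-quasimodes $\psi,\psi'\in\mathcal H_N$, and all non-isotropic $n$ with $|n|\leqslant N^{1/8}$.
\end{theorem}

The approach of \cite{KR,KORS} bounds matrix elements through traces and counts solutions of congruences. We use only the commutation relations among the operators $T_N(nA^t)$. By Lemma~\ref{Uncertainty}, their matrix elements are small on average once the commutator phases oscillate. For Pauli operators, inequalities of this type, involving the Lov\'asz number of the commutation graph, are known in quantum information theory \cite{HO}. At an isotropic frequency the same operators commute, and their joint spectrum consists of torsion points moving under the classical map. Either way, we are led to exponential sums along an orbit.

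For $N\in\NS$, we estimate these sums in Theorem~\ref{ShortSums} by $p$-adic stationary phase and by differencing within a class of phases closed under that operation, as in Mili\'cevi\'c's $p$-adic $A$-process \cite{Milicevic}. Bounds for such sums go back to Korobov \cite{Korobov}; see \cite{MS} for matrix recurrences. We give a proof because we need every ergodic $A$ and every prime. For typical $N$, we follow \cite{KORS} in isolating one split prime factor and applying a theorem of Bourgain \cite{BourgainMordell}.

Two questions remain open. We do not know whether the congruence on $A$ can be dropped from the converse in Theorem~\ref{PrimePower} when $2\in S$. Also, Theorem~\ref{DensityOne} identifies the closed convex hull of the semiclassical measures along $\mathcal N$, but does not say whether each of its non-ergodic points is attained.

We write $e(x)=e^{2\pi ix}$, and often $T$ and $U$ for $T_N$ and $U_N$. Inner products are linear in the first variable. Implied constants may depend on $A$ and $S$.

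\section{Preliminaries on Weyl operators and orbits}
\label{Preliminaries}

From \eqref{Weyl}, we have $T(n)^*=T(-n)$ and
\begin{equation}
\label{Relations}
\begin{gathered}
T(m)T(n)=e\left(\frac{\omega(m,n)}{2N}\right)T(m+n)=e\left(\frac{\omega(m,n)}{N}\right)T(n)T(m),\\
T(Nn)=(-1)^{NQ(n)}.
\end{gathered}
\end{equation}
The operators $T(n)$ act irreducibly, depend only on $n\bmod2N$, and have trace zero unless $n\in N\Z^{2g}$.

If $\Lambda$ is primitive and isotropic of rank $r$, then $T$ restricts to a representation of $\Lambda$, all of whose characters satisfy \eqref{BS}. Conversely, if $Y=Y(\Lambda,\xi)$ satisfies \eqref{BS}, the projection onto the $\xi$-eigenspace is
\begin{equation}
\label{Projection}
\Pi_Y=N^{-r}\sum_{m\in\Lambda/N\Lambda}\overline{\xi(m)}\,T(m),\qquad\operatorname{tr}\Pi_Y=N^{g-r},\qquad U\Pi_YU^*=\Pi_{AY}.
\end{equation}

The phases in the first line of \eqref{Relations} tend to $1$. Hence, by Bochner's theorem, every bounded sequence of vectors has a subsequence with a positive \emph{limit measure} in the sense of \eqref{Limit}. We record a standard fact about such measures.

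\begin{lemma}
\label{Singular}
If $v_N$ and $v'_N$ have mutually singular limit measures $\mu$ and $\mu'$, then $\langle T(n)v_N,v'_N\rangle\to0$ for every $n$.
\end{lemma}

\begin{proof}
By polarization, any subsequential limit of these inner products is $\hat\rho(n)$ for a complex measure $\rho$. The limit measure of $v_N+zv'_N$ is $\mu+2\operatorname{Re}(\bar z\rho)+|z|^2\mu'$, and it is positive for all $z\in\mathbb C$. Thus $|\rho(E)|^2\leqslant\mu(E)\mu'(E)$ for all Borel sets $E$, and so $\rho=0$.
\end{proof}

Note that $m_Y$ and $m_{Y'}$ are mutually singular whenever $Y\neq Y'$.

Let $P$ be the product of the primes in $S\cup\{2\}$; for Theorem~\ref{DensityOne}, take $S=\{2\}$. Fix a power $B=A^b$, $b\geqslant1$, with $B\equiv I\pmod{P^2}$, and set
\[ R=\Q[B]\cap\mathrm M_{2g}(\Z). \]
This is a commutative ring of rank $d\leqslant2g$, with $B^{-1}\in R$ and $B\in1+P^2R$. By ergodicity, $B^h-1$ is invertible in $\Q[B]$ for all $h\neq0$.

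For $p\mid P$, put $R_p=R\otimes\Z_p$ and $L=\log_pB\in p^2R_p$. Then $B^t=\exp(tL)$, and $L^i/i!\in R_p$ tends to zero. Moreover, $B^h-1$ equals $hL$ times a unit of $R_p$. With $c=|\det(B-1)|$, we have $c(B-1)^{-1}\in R$, and therefore
\begin{equation}
\label{Ideals}
chR_p\subset(B^h-1)R_p\subset hR_p\qquad(h\in\Z).
\end{equation}

\begin{lemma}
\label{Isotropic}
Let $m,n\in\Z^{2g}$.
\begin{enumerate}
\item The vector $n$ is isotropic if and only if $\omega(n,nr)=0$ for all $r\in R$.
\item If $m$ and $n$ are isotropic, and $m+nB^t$ is isotropic for infinitely many $t\in\Z$, then $\omega(m,n)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell:R\to\Z$ be linear. Then $\ell(B^t)$ is given by a convergent power series on $\Z_2$. By Strassman's theorem, if it vanishes at infinitely many integers, then it vanishes identically, and so $\ell=0$.

If $n$ lies in an isotropic subspace preserved by $A^k$, then $\omega(n,nB^{kt})=0$ for all $t$, which gives one direction of (1). For the other, $\omega(nB^s,nB^t)=\omega(n,nB^{t-s})$ shows that $n\Q[B]$ is isotropic.

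In (2), we have for infinitely many $t$ that
\[ 0=\omega\big(m+nB^t,(m+nB^t)B\big)=\omega\big(m,n(B-B^{-1})B^t\big). \]
Hence $\omega(m,n(B-B^{-1})r)=0$ for all $r\in\Q[B]$, and we may take $r=(B-B^{-1})^{-1}$.
\end{proof}

Finally, if $\psi$ and $\psi'$ are $\epsilon$-quasimodes with parameters $\lambda$ and $\lambda'$, then
\begin{equation}
\label{Transport}
\langle T(nA^t)\psi,\psi'\rangle=(\lambda\overline{\lambda'})^t\langle T(n)\psi,\psi'\rangle+O\big(|t|N^{-\epsilon}\big).
\end{equation}

\section{Exponential sums along orbits}

In this section, $u$ is a character of the additive group of $R$, of finite order $q$, and every prime factor of $q$ divides $P$. By \eqref{Ideals}, the function $t\mapsto u(B^t)$ has period $q$. For $h\neq0$, the character $u_h(r)=u((B^h-1)r)$ is of the same kind, and \eqref{Ideals} shows that its order $q_h$ satisfies
\begin{equation}
\label{Orders}
\frac q{c|h|}\leqslant q_h\leqslant\frac q{(q,h)}.
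\end{equation}
We begin with complete sums.

\begin{lemma}[Stationary phase]
\label{Complete}
We have $q^{-1}\sum_{t\bmod q}u(B^t)\ll q^{-1/(4g)}$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, we may assume that $q=p^k$. Then $u(r)=e(\ell(r)/p^k)$ for a linear form $\ell:R\to\Z$ not divisible by $p$. Put $F(t)=\ell(\exp tL)$. At every point of $\Z_p$, the Taylor coefficients of $F$ and of $F'$ lie in $\Z_p$. With $j=\lceil k/2\rceil$, we therefore have
\[ F(t+p^js)\equiv F(t)+p^jsF'(t)\pmod{p^k}. \]
Averaging over $s$ bounds our mean value by the Haar measure of
\[ E=\{t\in\Z_p:|F'(t)|_p\leqslant\eta\},\qquad\eta=p^{-\lfloor k/2\rfloor}. \]

The element $L$ is invertible in $\Q_p[B]=\Q_p[L]$, so $L,\dots,L^d$ span this algebra. Hence the $\Z_p$-span of $L^{i+1}/i!$ $(0\leqslant i<d)$ contains $p^aR_p$, for some $a$ depending only on $B$ and $p$. The form $r\mapsto\ell(r\exp tL)$ maps $R_p$ onto $\Z_p$. It follows that, at every $t$, one of the first $d$ Taylor coefficients of $F'$ has absolute value at least $p^{-a}$.

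Put $\rho=\eta^{1/d}$. We may assume that $\rho<p^{-a}$, as otherwise $k$ is bounded. Suppose that $t_0,\dots,t_{d-1}\in E$ are congruent modulo $p^{a+1}$ and have mutual distances at least $\rho$. Choose $i<d$ so that the $i$th Taylor coefficient of $F'$ at $t_0$ has absolute value at least $p^{-a}$. The divided difference of $F'$ at $t_0,\dots,t_i$ is congruent to this coefficient modulo $p^{a+1}$, so its absolute value is also at least $p^{-a}$. By Lagrange's formula, however, it is at most $\eta\rho^{-i}\leqslant\rho$, a contradiction.

Thus $E$ is covered by at most $dp^{a+1}$ balls of radius $\rho$, and has measure $O(p^{-k/(2d)})$.
\end{proof}

\begin{theorem}
\label{ShortSums}
For each $C\geqslant1$ there is a $\delta=\delta(C,g)>0$ such that, whenever $I$ is an interval of $H$ integers and $q\leqslant H^C$,
\[ \Sigma(u,I):=\frac1H\sum_{t\in I}u(B^t)\ll_C\min(q,H)^{-\delta}. \]
\end{theorem}

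\begin{proof}
We show by induction on $s\geqslant2$ that the bound holds for $q\leqslant H^{s/4}$, with exponent $\delta_s=16^{2-s}/(4g)$. If $q\leqslant H^{1/2}$, then splitting $I$ into periods and using Lemma~\ref{Complete} gives $\Sigma(u,I)\ll q^{-1/(4g)}+q/H$. This settles $s=2$.

Now let $H^{1/2}<q\leqslant H^{(s+1)/4}$. Let $D$ be the least divisor of $q$ with $D\geqslant H^{1/4}$, so that $D\leqslant PH^{1/4}$, and put $K=\lceil H^{1/8}\rceil$. Then
\[ \Sigma(u,I)=\frac1H\sum_{t\in I}\frac1K\sum_{h=1}^Ku(B^{t+Dh})+O\left(\frac{DK}H\right). \]
Since $u(B^{t+Dh})\overline{u(B^{t+Dh'})}=u_{D(h-h')}(B^{t+Dh'})$, the Cauchy--Schwarz inequality gives
\[ |\Sigma(u,I)|^2\ll H^{-1/8}+\max_{0<|h|<K}\ \max_{|I'|=H}|\Sigma(u_{Dh},I')|. \]
By \eqref{Orders}, we have $H^{1/8}\ll q_{Dh}\leqslant H^{s/4}$. The induction hypothesis bounds the right-hand side by $O(H^{-\delta_s/8})$, as required.
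\end{proof}

\section{Non-isotropic frequencies}

\begin{lemma}[Uncertainty principle]
\label{Uncertainty}
Let $W_1,\dots,W_H$ be unitary operators with $W_s^*W_t=\phi_{st}W_tW_s^*$ for scalars $\phi_{st}$. Then, for all unit vectors $\psi$ and $\psi'$,
\[ \sum_{t=1}^H|\langle W_t\psi,\psi'\rangle|^2\leqslant\|\phi\|\leqslant\Big(\max_s\sum_{s'}\Big|\sum_t\phi_{st}\overline{\phi_{s't}}\Big|\Big)^{1/2}, \]
where $\|\phi\|$ is the operator norm of the matrix $(\phi_{st})$.
\end{lemma}

\begin{proof}
Put $z_t=\overline{\langle W_t\psi,\psi'\rangle}$ and $v_t=\overline{z_t}W_t^*\psi$. Then
\begin{align*}
\Big(\sum_t|z_t|^2\Big)^2&\leqslant\Big\|\sum_tz_tW_t\psi\Big\|^2=\sum_{s,t}\overline{z_s}z_t\phi_{st}\langle W_tW_s^*\psi,\psi\rangle\\
&=\sum_{s,t}\phi_{st}\langle v_s,v_t\rangle\leqslant\|\phi\|\sum_t\|v_t\|^2=\|\phi\|\sum_t|z_t|^2.
\end{align*}
This is the first inequality. The second is Schur's test for the Hermitian matrix $\phi\phi^*$.
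\end{proof}

\begin{proof}[Proof of Theorem~\ref{Decay}]
Let $H=\lceil N^{\epsilon/2}\rceil$, and apply Lemma~\ref{Uncertainty} to $W_t=T(nB^t)$. By \eqref{Relations},
\[ \phi_{st}=u(B^{t-s}),\qquad u(r)=e\big(-\omega(n,nr)/N\big). \]
By Lemma~\ref{Isotropic}, the integer $\omega(n,nr)$ is non-zero for some $r$ in a fixed basis of $R$. Hence the order of $u$ is $\gg N/|n|^2$, and it divides $N$. By \eqref{Orders}, the order of $u_h$ is $\gg N^{1/4}$ for $0<|h|<H$.

For $s\neq s'$, Theorem~\ref{ShortSums} now gives
\[ \sum_t\phi_{st}\overline{\phi_{s't}}=\sum_tu_{s'-s}(B^{t-s'})\ll HN^{-\delta'} \]
with some $\delta'=\delta'(g,\epsilon)>0$. So $\|\phi\|^2\ll H+H^2N^{-\delta'}$, and \eqref{Transport} yields
\[ |\langle T(n)\psi,\psi'\rangle|^2\ll\frac{\|\phi\|}H+H^2N^{-2\epsilon}\ll H^{-1/2}+N^{-\delta'/2}+N^{-\epsilon}.\qedhere \]
\end{proof}

We turn to typical $N$. Let $\theta_1,\dots,\theta_j$ be the distinct eigenvalues of $B$, and let $K$ be the field they generate. Let $\Theta$ consist of the $\theta_i$ and the ratios $\theta_i/\theta_{i'}$ with $i\neq i'$. Each element of $\Theta$ is a unit congruent to $1$ modulo $4$ and different from $1$, so it is not a root of unity.

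Call a prime $p$ \emph{good} if it splits completely in $K$ and all elements of $\Theta$ have order greater than $p^{1/3}$ modulo a prime of $K$ above $p$. Let $\tau(N')$ be the order of $B$ modulo $N'$. We define $\mathcal N$ as the set of all $N=pN'$ such that
\begin{equation}
\label{DefN}
p\text{ is good},\quad p\nmid N',\quad\log p\geqslant\sqrt{\log N},\quad\big(\tau(N'),p(p-1)\big)\leqslant p^{1/6}.
\end{equation}

\begin{lemma}
\label{Density}
The set $\mathcal N$ has density one.
\end{lemma}

\begin{proof}
A split prime $p\leqslant z$ that is not good divides the norm of $\prod_{\theta\in\Theta}\prod_{i\leqslant z^{1/3}}(\theta^i-1)$. There are therefore $O(z^{2/3})$ such primes. Put $y=\exp\sqrt{\log x}$. By the Chebotarev theorem, the sum of $1/p$ over good primes in $(y,\sqrt x\,]$ tends to infinity with $x$. Tur\'an's variance argument then shows that all but $o(x)$ integers $N\leqslant x$ have such a prime factor. All but $O(x/y)$ of them are free of square factors $p^2$ with $p>y$. It remains to treat the last condition in \eqref{DefN}.

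Put $E=(2g)!$ and $\eta=1/(2g+1)!$. For a prime $l$, the order $\tau(l^a)$ divides $l^{a+2g}(l^E-1)$. Suppose that a prime power $k=r^i$ divides $\tau(N')$. Then either $r^{\lceil i/(2g+1)\rceil}\mid N'$, or $N'$ has a prime factor $l$ with $l^E\equiv1\pmod k$. Such primes $l$ exceed $k^{1/E}$ and lie in at most $2E$ classes modulo $k$. By the Brun--Titchmarsh inequality, the sum of $1/l$ over those $l\leqslant x$ is $\ll k^{-1/E}+(\log\log x)/\varphi(k)$. Hence
\[ \#\{N'\leqslant x/p:k\mid\tau(N')\}\ll\frac xp\,k^{-\eta}\log\log x. \]
Separating the prime powers $r^i\leqslant\sqrt{\log p}$ from the others, we obtain
\begin{align*}
\sum_{N'\leqslant x/p}\log\big(\tau(N'),p(p-1)\big)&\ll\frac{x\log\log x}p\sum_{r^i\mid p(p-1)}\frac{\log r}{r^{i\eta}}\\
&\ll\frac{x\log\log x}p(\log p)^{1-\eta/2}.
\end{align*}
So, for $p>y$, the last condition in \eqref{DefN} fails for $\ll(x/p)(\log x)^{-\eta/4}\log\log x$ values of $N'$. The sum of this over $p\leqslant\sqrt x$ is $o(x)$.
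\end{proof}

We use the following result of Bourgain \cite[Theorem 2]{BourgainMordell}. Given $j\geqslant1$ and $\epsilon>0$, there is a $\delta>0$ such that
\begin{equation}
\label{Mordell}
\sum_{t\bmod(p-1)}e\left(\frac{a_1\vartheta_1^t+\dots+a_j\vartheta_j^t}p\right)\ll_{j,\epsilon}p^{1-\delta}
\end{equation}
whenever $a_i,\vartheta_i\in\mathbb F_p^\times$, and all $\vartheta_i$ and $\vartheta_i/\vartheta_{i'}$ $(i\neq i')$ have order greater than $p^\epsilon$.

\begin{lemma}
\label{DecayN}
Fix $k\geqslant1$ and a non-isotropic $n$. If $\psi_N$ are unit eigenvectors of $U_N^k$, then $\langle T(n)\psi_N,\psi_N\rangle\to0$ as $N\to\infty$ in $\mathcal N$.
\end{lemma}

\begin{proof}
Write $N=pN'$ as in \eqref{DefN}, so that $p\to\infty$. Put $\tau=k\tau(N')$ and $H=p(p-1)$. We apply Lemma~\ref{Uncertainty} to $W_t=T(nB^{\tau t})$, $1\leqslant t\leqslant H$. All the numbers $\langle W_t\psi_N,\psi_N\rangle$ equal $\langle T(n)\psi_N,\psi_N\rangle$, so it suffices to show that $\|\phi\|=o(H)$.

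By Lemma~\ref{Isotropic}, the sequence $f(t)=\omega(n,nB^t)$ is not identically zero. Thus $f(t)=\sum_iP_i(t)\theta_i^t$, with polynomials $P_i$ over $K$ of degree less than $2g$, not all zero. We have $f(\tau t)\equiv f(0)=0\pmod{N'}$, and $p\nmid\tau$ for large $p$. Reducing modulo a prime of $K$ above $p$, we find for large $p$ that
\[ \phi_{st}=e\left(\frac{F(t-s)}p\right),\qquad F(t)=\sum_iQ_i(t)\vartheta_i^t, \]
where $Q_i\in\mathbb F_p[t]$ have degree less than $2g$ and, say, $Q_1\neq0$. Here $\vartheta_i$ is the reduction of $\theta_i^\tau$. By \eqref{DefN}, the $\vartheta_i$ and their ratios have order greater than $p^{1/7}$.

The function $F$ has period $H$. With $h=s'-s$, therefore,
\[ \sum_t\phi_{st}\overline{\phi_{s't}}=\sum_{t\bmod H}e\left(\frac1p\sum_i\big(Q_i(t+h)\vartheta_1^{0}\vartheta_i^h-Q_i(t)\big)\vartheta_i^t\right). \]
For all but a proportion $p^{-1/7}$ of $h\bmod H$, we have $\vartheta_1^h\neq1$. The polynomial $Q_1(t+h)\vartheta_1^h-Q_1(t)$ is then non-zero, and has fewer than $2g$ roots modulo $p$. For each other class of $t$ modulo $p$, we sum over $t\bmod(p-1)$ by \eqref{Mordell}, omitting the terms with zero coefficient. This gives $\|\phi\|^2\ll H^2(p^{-1/7}+p^{-\delta})$.
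\end{proof}

\section{Application to semiclassical measures}

The vanishing of the non-isotropic Fourier coefficients already forces a geometric structure.

\begin{lemma}
\label{Structure}
Let $\mu$ be an $A$-invariant probability measure with $\hat\mu(n)=0$ for all non-isotropic $n$. Then, for almost every $B$-ergodic component $\nu$ of $\mu$, the support of $\hat\nu$ spans a $B$-invariant isotropic subspace.
\end{lemma}

\begin{proof}
Let $n$ be non-isotropic. For $s\neq t$, the vector $n(B^s-B^t)$ generates the same $\Q[B]$-module as $n$, so it is non-isotropic too. Hence the functions $e(nB^t\cdot x)$ are orthonormal in $L^2(\mu)$, and their averages tend to zero. By the ergodic theorem, $\hat\nu(n)=0$ for almost every $\nu$.

Fix a $\nu$ for which this holds at all non-isotropic $n$, and suppose that $\hat\nu(m)\hat\nu(n)\neq0$. By ergodicity,
\[ \frac1H\sum_{t=1}^H\hat\nu(m+nB^t)\longrightarrow\hat\nu(m)\hat\nu(n). \]
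So $m+nB^t$ is isotropic for infinitely many $t$, and Lemma~\ref{Isotropic} gives $\omega(m,n)=0$. The support of $\hat\nu$ is $B$-invariant because $\nu$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{DensityOne}(1)]
By Lemmas~\ref{Density} and~\ref{DecayN}, the set $\mathcal N$ has density one and Lemma~\ref{Structure} applies to $\mu$. If $\hat\nu$ is supported on a primitive lattice $\Lambda$, then $\nu$ is invariant under translations by $Y(\Lambda,1)$. The $A$-ergodic components of $\mu$ are the averages $\frac1b\sum_{j<b}A^j_*\nu$ of its $B$-ergodic components, so they are coisotropic.
\end{proof}

For $N\in\NS$, we can also control the isotropic frequencies.

\begin{proof}[Proof of the first assertion of Theorem~\ref{PrimePower}]
Let $\mu$ be the limit measure of $\epsilon$-quasimodes $\psi_N$ with $N\in\NS$. It is $A$-invariant by \eqref{Transport}. For $x\in\T^{2g}$, put
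\[ \Lambda(x)=\{n\in\Z^{2g}:nB^t\cdot x\in\Q/\Z\text{ for all }t\in\Z\}. \]
This is a primitive $B$-invariant lattice. We claim that, for every $n$,
\begin{equation}
\label{Claim}
\hat\mu(n)=\int_{\{x\,:\,n\in\Lambda(x)\}}e(n\cdot x)\,\mathrm d\mu(x).
\end{equation}
This is clear for $n=0$.

If $n$ is non-isotropic, then Theorem~\ref{Decay} gives $\hat\mu(kn)=0$ for all $k\neq0$. The image of $\mu$ under $x\mapsto n\cdot x$ is then Lebesgue measure on the circle. Hence
\begin{equation}
\label{Null}
\mu\{x:n\in\Lambda(x)\}=0,
\end{equation}
and both sides of \eqref{Claim} vanish.

Now let $n\neq0$ be isotropic, and put $\Lambda_n=n\Q[B]\cap\Z^{2g}$. Let $\nu_N$ be the spectral measure of $\psi_N$ for the representation $T|_{\Lambda_n}$. It is a probability measure on the dual torus $\widehat{\Lambda_n}$, supported on characters that satisfy \eqref{BS}, and so have order dividing $2N$. The measures $\nu_N$ converge weakly to the image $\nu$ of $\mu$ in $\widehat{\Lambda_n}$.

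After passing to a subsequence, the same for all $n$, we may assume that $\nu_N(\{\xi\})$ tends to a limit $w(\xi)$ for every $\xi$ of finite order. The weights $w$ are $B$-invariant, by \eqref{Projection} and the quasimode property. By weak convergence, $\nu'=\nu-\sum_\xi w(\xi)\delta_\xi$ is a positive measure.

Fix $k\neq0$, and let $H=\lceil N^{\epsilon/2}\rceil$. By \eqref{Transport},
\[ \hat\mu(kn)=\int\frac1H\sum_{t=1}^H\xi(knB^t)\,\mathrm d\nu_N(\xi)+o(1). \]
The subgroup $knR$ has finite index in $\Lambda_n$. So, if $\xi$ has order greater than $Z$, the character $r\mapsto\xi(knr)$ of $R$ has order $\gg_{k,n}Z$. By Theorem~\ref{ShortSums}, such $\xi$ contribute $O_{k,n}(Z^{-\delta})+o(1)$. There are finitely many other $\xi$, and for each of them the inner average tends to the mean over its finite $B$-orbit. Letting $N\to\infty$ and then $Z\to\infty$, and using the invariance of $w$, we get
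\begin{equation}
\label{Atoms}
\hat\mu(kn)=\sum_\xi w(\xi)\xi(kn)\qquad(k\neq0).
\end{equation}

Thus the image of $\nu'$ under $\xi\mapsto\xi(n)$ is a multiple of Lebesgue measure, and $\nu'$ has no atoms. It follows that $w(\xi)=\nu(\{\xi\})$ for every $\xi$ of finite order. Since $n\in\Lambda(x)$ exactly when the image of $x$ in $\widehat{\Lambda_n}$ has finite order, \eqref{Atoms} with $k=1$ is \eqref{Claim}.

For each $x$, the character $\xi_x(n)=e(n\cdot x)$ of $\Lambda(x)$ has finite order. The set $Y(x)=Y(\Lambda(x),\xi_x)$ is periodic, and $Y(Ax)=AY(x)$. There are only countably many such sets. Put $c_Y=\mu\{x:Y(x)=Y\}$, so that $c_Y=c_{AY}$ and $\sum c_Y=1$. For $Y=Y(\Lambda,\xi)$, the coefficient $\widehat{m_Y}(n)$ equals $\xi(n)$ if $n\in\Lambda$, and vanishes otherwise. So \eqref{Claim} says precisely that $\mu=\sum_Yc_Ym_Y$.

Finally, suppose that $c_Y>0$. By \eqref{Null}, every $n\in\Lambda$ is isotropic. As $\Lambda$ is $B$-invariant, Lemma~\ref{Isotropic}(2) shows that $Y$ is coisotropic. For non-zero $n\in\Lambda$, the restriction of $\xi$ to $\Lambda_n$ is an atom of $\nu$. It therefore has positive weight $w$, and is an atom of $\nu_N$ for all large $N$ in our subsequence. Thus \eqref{BS} holds at $n$ for these $N$. Both sides of \eqref{BS} are characters of $\Lambda$, so letting $n$ run through a basis shows that $Y$ is $S$-admissible.
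\end{proof}

\section{Construction of eigenfunctions}

We now prove the two converses. Both constructions extend that of Kelmer \cite{Kelmer}. For Theorem~\ref{PrimePower}, we must also arrange that the pieces attached to different orbits share an eigenvalue.

\begin{proof}[Proof of the second assertion of Theorem~\ref{PrimePower}]
The set of semiclassical measures is closed, so we may assume that the sum \eqref{Mixture} is finite. Put $\kappa=2$ if $2\in S$, and $\kappa=1$ otherwise. Let $M\to\infty$ through multiples of $\kappa$ in $\NS$ such that every $Y$ in the sum satisfies \eqref{BS} with $M$ in place of $N$. Take $N=\kappa M^2$.

Let $V\subset\mathcal H_N$ be the space of functions that are supported on $M\Z^g$ and periodic modulo $\kappa M$. By \eqref{Weyl},
\[ V=\{v:T_N(\kappa Mn)v=(-1)^{\kappa Q(n)}v\text{ for all }n\in\Z^{2g}\}. \]
Hence $U$ preserves $V$. By \eqref{Relations}, the spaces $T_N(m)V$ are mutually orthogonal for distinct $m$ modulo $M$.

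Rescaling by $M$ identifies $V$ with $\mathcal H_\kappa$, and $T_N(Mn)|_V$ with $T_\kappa(n)$. If $\kappa=1$, then $V$ is a line. If $\kappa=2$, then $A\equiv I\pmod4$ gives $T_2(nA)=T_2(n)$, so $U|_V$ commutes with an irreducible family. In either case, $U$ acts on $V$ by a scalar $\lambda$.

For $Y=Y(\Lambda,\xi)$ in the sum, let
\[ V_Y=\{v\in V:T_N(Mm)v=\xi(Mm)v\text{ for all }m\in\Lambda\}. \]
The character $\xi^M$ is $(-1)^Q$ if $\kappa=1$, and trivial if $\kappa=2$. It thus satisfies \eqref{BS} with $\kappa$ in place of $N$, and $V_Y\neq0$ by \eqref{Projection}. Also $V_{AY}=UV_Y=V_Y$. Choose unit vectors $v_Y\in V_Y$ with $v_{AY}=v_Y$, and put
\[ \psi_Y=M^{-r/2}\sum_{m\in\Lambda/M\Lambda}\overline{\xi(m)}\,T_N(m)v_Y,\qquad r=\operatorname{rank}\Lambda. \]
The terms do not depend on the representatives $m$. They are orthonormal because $\Lambda$ is primitive. So $\psi_Y$ is a unit vector, and $U\psi_Y=\lambda\psi_{AY}$.

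If $n\in\Lambda$, then $T(n)\psi_Y=\xi(n)\psi_Y$. If $n\notin\Lambda$, then $n\notin\Lambda+M\Z^{2g}$ for large $M$, and $T(n)\psi_Y$ is orthogonal to $\psi_Y$. Hence $\psi_Y$ has limit measure $m_Y$. The vector $\sum_Y\sqrt{c_Y}\,\psi_Y$ is an eigenvector of $U$. By Lemma~\ref{Singular}, its norm tends to $1$ and its limit measure is $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{DensityOne}(2)]
Let $\mu$ be ergodic and coisotropic. Then $\hat\mu$ vanishes at all non-isotropic $n$. By Lemma~\ref{Structure}, $\mu=\frac1b\sum_{j<b}A^j_*\nu$ for a $B$-ergodic $\nu$ whose Fourier coefficients are supported on a primitive $B$-invariant isotropic lattice $\Lambda$. We enlarge $\Lambda$ so that it is maximal with these properties.

The measure $\nu$ is the $Y(\Lambda,1)$-invariant lift of its image in $\widehat\Lambda$, and $B$ acts ergodically on this torus. By a theorem of Marcus \cite{Marcus}, every invariant probability measure of an ergodic toral automorphism is a weak limit of measures equidistributed on periodic orbits. These orbits consist of torsion points. It therefore suffices to realize the measure $\frac1k\sum_{j<k}m_{A^jY}$, where $Y=Y(\Lambda,\xi)$ and $k$ is the exact period of $Y$ under $A$.

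Any subset of $\mathcal N$ of density one contains infinitely many even multiples $N$ of the order of $\xi$, and \eqref{BS} holds for these. By \eqref{Projection}, the range of $\Pi_Y$ is non-zero and is preserved by $U^k$. Choose in it a unit vector $v$ with $U^kv=\lambda^kv$. There are three cases for the limit of $\langle T(n)v,v\rangle$.
\begin{itemize}
\item If $n\in\Lambda$, it equals $\xi(n)$.
\item If $\omega(m,n)\neq0$ for some $m\in\Lambda$, then for large $N$ the vectors $v$ and $T(n)v$ have different eigenvalues under $T(m)$. The limit is $0$.
\item If $n\notin\Lambda$ and $\omega(\Lambda,n)=0$, then $n$ is non-isotropic by the maximality of $\Lambda$. The limit is $0$ by Lemma~\ref{DecayN}.
\end{itemize}
So $v$ has limit measure $m_Y$, and $U^jv$ has limit measure $m_{A^jY}$. The vector $k^{-1/2}\sum_{j<k}\lambda^{-j}U^jv$ is an eigenvector of $U$, and by Lemma~\ref{Singular} it has the required limit measure.
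\end{proof}

\begin{proof}[Proof of Corollary~\ref{QUE}]
If no power of $A$ preserves a non-zero rational isotropic subspace, then every $n\neq0$ is non-isotropic, and Theorem~\ref{Decay} and Lemma~\ref{DecayN} apply.

Otherwise, let $\Lambda\neq0$ be the lattice of integer points in such a subspace. The set $Y=Y(\Lambda,(-1)^Q)$ satisfies \eqref{BS} for every $N$, and has some finite period $k$. The positive operator $\sum_{j<k}\Pi_{A^jY}$ commutes with $U$ and has norm at least $1$. Choose a joint unit eigenvector $\psi$ on which it acts by a scalar at least $1$. The $k$ numbers $\langle\Pi_{A^jY}\psi,\psi\rangle$ are equal, so $\langle\Pi_Y\psi,\psi\rangle\geqslant1/k$. Along any sequence of $N$, every limit measure of these eigenvectors has $\mu(Y)\geqslant1/k$, and so is not Lebesgue measure.
\end{proof}

\end{document}
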